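\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,mathtools,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand\E{\mathbb{E}}
\newcommand\Z{\mathbb{Z}}
\newcommand\R{\mathbb{R}}
\newcommand\T{\mathbb{T}}
\newcommand\C{\mathbb{C}}
\newcommand\N{\mathbb{N}}
\newcommand\F{\mathbb{F}}
\newcommand\D{\mathbb{D}}
\newcommand\eps{\varepsilon}
\newcommand\Poly{\mathrm{Poly}}
\newcommand\agr{\operatorname{agr}}
\newcommand\cA{\mathcal{A}}
\newcommand\cF{\mathcal{F}}
\newcommand\cP{\mathcal{P}}
\newcommand\cT{\mathcal{T}}
\newcommand\cW{\mathcal{W}}

\begin{document}

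\title[Testing correlation with classical polynomials]{A constant-query test for correlation with classical polynomials, and an inverse theorem for polynomials of bounded depth}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
The Gowers norm $U^{d+1}(\F_p^n)$ characterizes correlation with classical polynomials of degree $d$ only when $d\le p$. Hatami and Lovett asked whether some other test, making a number of queries independent of the size of the correlation, can detect correlation with classical cubics over $\F_2$. We show that such a test exists for every prime and every degree. It consists of a single random parity check of the Reed--Muller code, and for cubics over $\F_2$ it can be taken to have $56$ queries. More generally, for each degree $d$ and depth $k$ we construct an average over a linear pattern that is large precisely on the functions that correlate with a polynomial of degree at most $d$ and depth at most $k$. The proof puts to positive use the cocycle obstruction behind the non-measurability theorem of Jamneshan, Shalom, and Tao.
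\end{abstract}

\subjclass[2020]{Primary 11B30; Secondary 68W20, 94B35, 05D10.}

\maketitle

\section{Introduction}

Fix a prime $p$, and write $G=\F_p^n$, $\T=\R/\Z$, $\D=\{\zeta\in\C:|\zeta|\le1\}$ and $e(\theta)=e^{2\pi i\theta}$. For $s\ge1$, the Gowers norm of $f\colon G\to\C$ is given by
$$\|f\|_{U^s}^{2^s}\coloneqq\E_{x,h_1,\dots,h_s\in G}\,\Delta_{h_1}\cdots\Delta_{h_s}f(x),\qquad \Delta_hf(x)\coloneqq f(x+h)\overline{f(x)}.$$
A function $P\colon G\to\T$ is a \emph{polynomial of degree at most $d$} if it is annihilated by every product of $d+1$ operators $\partial_hP(x)\coloneqq P(x+h)-P(x)$. We write $\Poly^{d,k}(G)$ for the group of such polynomials with $p^{k+1}P=0$; these are the polynomials of \emph{depth} at most $k$. The elements of $\Poly^{d,0}(G)$ are the \emph{classical} polynomials, that is, the functions $P/p$ with $P\in\F_p[x_1,\dots,x_n]$ of degree at most $d$. We measure correlation by
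$$\|f\|_{d,k}\coloneqq\max_{P\in\Poly^{d,k}(G)}|\E_{x\in G}f(x)e(-P(x))|.$$
Up to additive constants, every polynomial of degree at most $d$ has depth less than $d/(p-1)$, so we always assume that $k\ge0$ and $k(p-1)<d$.

The inverse theorem of Bergelson, Tao, and Ziegler \cite{btz,tz-high,tz-low} says that a function $f\colon G\to\D$ has large $U^{d+1}$ norm if and only if it correlates with a polynomial of degree at most $d$ and unrestricted depth. Since the norm is an average over configurations of $2^{d+1}$ points, this gives a test with $2^{d+1}$ queries that detects correlation of any fixed size, however small.

In coding theory the polynomials of interest are the classical ones, which form the Reed--Muller code. For $F\colon G\to\F_p$, let $\agr_d(F)\ge1/p$ be the largest proportion of points at which $F$ agrees with an element of $\F_p[x_1,\dots,x_n]$ of degree at most $d$.

\begin{question}[Correlation testing for Reed--Muller codes]\label{main-q}
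Given $p$ and $d$, is there a randomized test, querying $F$ at a number of points that depends only on $p$ and $d$, with the following property? For every $\eps>0$ there are $\delta>0$ and $\theta^-<\theta^+$, independent of $n$, such that the test accepts with probability at least $\theta^+$ when $\agr_d(F)\ge\frac1p+\eps$, and with probability at most $\theta^-$ when $\agr_d(F)\le\frac1p+\delta$.
\end{question}

The test is not allowed to depend on $\eps$. For $d=1$ and $d=2$ the question goes back to the linearity test of Blum, Luby, and Rubinfeld \cite{blr} and to work of Samorodnitsky \cite{sam}. The Gowers norm answers it when $d<p$ \cite{tz-high}, and also when $d=p$ \cite{bsst}. It stops working there. Lovett, Meshulam, and Samorodnitsky \cite{lms} and Green and Tao \cite{gt} showed that the elementary symmetric quartic $S_4$ over $\F_2$ has $\|(-1)^{S_4}\|_{U^4}\gg1$ but $\agr_3(S_4)=\frac12+o(1)$. Berger, Sah, Sawhney, and Tidor \cite{bsst} showed that the inverse theorem requires non-classical polynomials for every $d>p$.

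Hatami and Lovett \cite{hl-corr} studied tests of this kind in general. They proved that when the field is large enough in terms of the test, the Gowers norms are essentially the only affine-invariant examples, and they raised the first open case $p=2$, $d=3$ of Question \ref{main-q}; see also \cite{hhl}. They later showed \cite{hl-dist} that $\agr_d(F)$ can be estimated to within $\eps$ for all $p$ and $d$, but with a number of queries that grows as $\eps\to0$. To our knowledge Question \ref{main-q} has remained open for every pair $(p,d)$ with $d>p$.

We answer it in all cases. A \emph{pattern} with $q$ points consists of signs $\sigma_1,\dots,\sigma_q\in\{\pm1\}$ and forms
$$\ell_i(x,h_1,\dots,h_m)=x+v_{i1}h_1+\dots+v_{im}h_m,\qquad v_{ij}\in\F_p.$$
With the notation $f^{[1]}\coloneqq f$ and $f^{[-1]}\coloneqq\overline f$, the associated average is
$$\cT(f)\coloneqq\E_{x,h_1,\dots,h_m\in G}\prod_{i=1}^qf^{[\sigma_i]}(\ell_i(x,h_1,\dots,h_m)).$$

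\begin{theorem}[Inverse theorem for bounded depth]\label{main}
For every $p,d,k$ there is a pattern, with $q=q(p,d,k)$ points, such that the following hold for all $n$ and all $f\colon\F_p^n\to\D$.
\begin{itemize}
\item[(i)] (Invariance) $\cT(fe(P))=\cT(f)$ for all $P\in\Poly^{d,k}(\F_p^n)$.
\item[(ii)] (Direct estimate) $\cT(f)$ is real, and $\cT(f)\ge\|f\|_{d,k}^q$.
\item[(iii)] (Inverse estimate) If $\cT(f)\ge\delta>0$, then $\|f\|_{d,k}\ge c(p,d,k,\delta)>0$.
\end{itemize}
\end{theorem}

Thus $\cT$ plays the same role for $\Poly^{d,k}$ as $\|\cdot\|_{U^{d+1}}^{2^{d+1}}$ does for all polynomials of degree $d$. The case $k=0$ gives the following.

\begin{corollary}[Positive answer to Question \ref{main-q}]\label{rm}
Take the pattern of Theorem \ref{main} with $k=0$. For $F\colon\F_p^n\to\F_p$, let $\alpha(F)$ be the probability that $\sum_{i=1}^q\sigma_iF(\ell_i(x,h_1,\dots,h_m))=0$. Then $\alpha(F)=1$ when $F$ has degree at most $d$, and for $\eps,\delta>0$,
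\begin{align*}
\agr_d(F)\ge\tfrac1p+\eps&\implies\alpha(F)\ge\tfrac1p+\tfrac{\eps^q}p,\\
\alpha(F)\ge\tfrac1p+\delta&\implies\agr_d(F)\ge\tfrac1p+c(p,d,\delta),
\end{align*}
where $c(p,d,\delta)>0$.
\end{corollary}

The general construction uses Ramsey's theorem and produces a very large $q$. In the case singled out by Hatami and Lovett there is a small explicit test, built on the Fano plane.

\begin{theorem}[A $56$-query test for cubics]\label{cubic}
Let $F\colon\F_2^n\to\F_2$. Choose $b_1,b_2,b_3$, $c_0,c_1,c_2,c_3$, and $x_l$ for $l\in\F_2^3\setminus\{0\}$, uniformly and independently from $\F_2^n$. Write $v\cdot b=\sum_{i=1}^3v_ib_i$ and $l\cdot c=\sum_{i=1}^3l_ic_i$. Let $\alpha(F)$ be the probability that
\begin{equation}\label{fano}
\sum_{l\in\F_2^3\setminus\{0\}}\ \sum_{v\in l^\perp}\ \sum_{\omega\in\F_2}F\bigl(x_l+v\cdot b+\omega(c_0+l\cdot c)\bigr)=0.
\end{equation}
For every $\eps>0$ there is $\delta>0$, independent of $n$, such that if either of $\alpha(F)$ and $\agr_3(F)$ is at least $\frac12+\eps$, then the other is at least $\frac12+\delta$.
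\end{theorem}

\begin{remark}
No Gowers norm characterizes correlation with classical cubics over $\F_2$. The example $S_4$ rules out $U^s$ for $s\ge4$, and a random cubic rules out $s\le3$. So the classification in \cite{hl-corr} does not extend to small fields.
\end{remark}

\begin{remark}
The direct estimate in Theorem \ref{main} is polynomial, but we obtain no explicit bound in the inverse estimate, which depends on the regularity lemma for non-classical polynomials. We do not claim that $\cT^{1/q}$ is a norm, and we do not know the least possible number of queries, even for cubics.
\end{remark}

\subsection{Overview of proof}

Our starting point is the counterexample of Jamneshan, Shalom, and Tao \cite{jst} to the Bergelson--Tao--Ziegler conjecture. They exhibit a cocycle, defined on cubes in terms of a pair of classical quadratics, that is not an alternating sum of a function of the values of these quadratics at the vertices. To integrate it, they lift one quadratic to a $\Z/4\Z$-valued polynomial $R$ and use the second binary digit $\binom R2$ (whose derivatives had been computed in \cite{tz-low}). They conclude that certain polynomials cannot be recovered from a bounded number of translates of a function. We use this kind of obstruction to make a test blind to the polynomials that it ought to reject.

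Consider cubics over $\F_2$. Let $L\subset\F_2^m$ be a set on which every classical cubic sums to zero. Sample a non-classical cubic $P$ along a random affine map from $\F_2^m$. The sum of $P$ over $L$ then depends only on the restriction of the quadratic $2P$ to $\F_2^m$, and it plays the role of the cocycle. If it can be written as a sum of functions of the values of $2P$ at the individual points of $L$, then $e(P)$ can be corrected to pass the test. This is what happens when $L$ is a four-dimensional cube. Suppose, however, that some integer quadratic $R$ is even on $L$ and has $\sum_L\binom R2$ odd. Adding $R/4$ to the sampled polynomial then leaves $2P$ unchanged on $L$ and shifts the sum by $\frac12$, so no correction is possible. The configuration in \eqref{fano} carries such an $R$.

In general we ask for integer polynomials of prescribed degrees that take the value $p^j$ at one point of the configuration and vanish at the others. We call such a configuration \emph{isolating}. The results of Section \ref{rel-sec} show that an isolating configuration only detects polynomials whose base $p$ digits are controlled by $\Poly^{d,k}$. This gives the inverse estimate.

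The main difficulty is the direct estimate, because the average of $f$ over such a configuration may vanish by cancellation even when $\E f\ne0$. Shifting the points independently cures this, since the average becomes a product of means. The shifts destroy invariance under $\Poly^{d,k}$, but only by terms of degree $d-1$. We cancel those terms against further independently shifted copies of the whole configuration, and repeat this $d$ times. The key step, Proposition \ref{step}, is that the copies can be placed so that the configuration stays isolating.

Section \ref{cubic-sec} proves Theorem \ref{cubic}, where a simpler positivity argument is available. Sections \ref{iso-sec} and \ref{test-sec} prove Theorem \ref{main} and do not depend on Section \ref{cubic-sec}. Appendix \ref{app} contains the background on polynomials, including precise statements of the inverse theorem and the regularity lemma.

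\subsection{Notation}

We write $[m]=\{1,\dots,m\}$, and the zero polynomial has degree $-\infty$. For $u\in\{0,1\}^m$ and $S\subset[m]$ put $u^S\coloneqq\prod_{i\in S}u_i$. An \emph{$m$-cube} in $G$ is a map $z\colon\{0,1\}^m\to G$ of the form $z(u)=x+\sum_iu_ih_i$. These maps form a group $C^m(G)\cong G^{m+1}$. Writing $\partial_{h_S}\coloneqq\prod_{i\in S}\partial_{h_i}$, we have Newton's formula
\begin{equation}\label{newton}
P(z(u))=\sum_{S\subset[m]}u^S\,\partial_{h_S}P(x).
\end{equation}
A \emph{cube map} $M\colon\{0,1\}^m\to\{0,1\}^{m'}$ is a map each of whose coordinates is $0$, $1$, or one of $u_1,\dots,u_m$. If $z\in C^{m'}(G)$, then $z\circ M\in C^m(G)$.

Given $p,d,k$, we define a sequence by
\begin{equation}\label{profile}
a_0\coloneqq d,\qquad a_{j+1}\coloneqq\begin{cases}a_j-(p-1)&\text{if }j<k,\\ \lfloor a_j/p\rfloor&\text{if }j\ge k,\end{cases}
\end{equation}
and let $J>k$ be the first index with $a_J=0$. In both cases of \eqref{profile} one has
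\begin{equation}\label{growth}
a_j+1\le p(a_{j+1}+1).
\end{equation}
For classical polynomials, $a_j=\lfloor d/p^j\rfloor$.

\section{An inverse theorem for subsets of a cube}\label{rel-sec}

Let $m\ge1$, and let $L\subset\{0,1\}^m$ be non-empty. In this section we describe the polynomials that can be responsible for a large average over $L$.

\begin{definition}[Relations]
Let $(Q_u)_{u\in L}$ be polynomials on $G$ with $Q_u(0)=0$, and put $Q^S\coloneqq\sum_{u\in L}u^SQ_u$ for $S\subset[m]$. We call $(Q_u)_{u\in L}$ a \emph{relation} if $\deg Q^S<|S|$ for every $S$.
\end{definition}

On $\{0,1\}^m$, an integer polynomial $R$ of degree at most $s$ is an integer combination of the $u^S$ with $|S|\le s$. So every relation obeys
\begin{equation}\label{rel}
\deg\sum_{u\in L}R(u)Q_u<s\qquad\text{whenever }R\in\Z[u_1,\dots,u_m],\ \deg R\le s.
\end{equation}

The next lemma is a simple case of the near-orthogonality theorem of \cite{bfhhl}.

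\begin{lemma}[Non-relations are unbiased]\label{bias}
Let $(Q_u)_{u\in L}$ be polynomials with $Q_u(0)=0$ that do not form a relation. Then there is $S$ with $D\coloneqq\deg Q^S\ge1$ such that
$$\Bigl|\E_{z\in C^m(G)}\,e\Bigl(\sum_{u\in L}Q_u(z(u))\Bigr)\Bigr|\le\|e(Q^S)\|_{U^D}.$$
\end{lemma}

\begin{proof}
By \eqref{newton} the phase equals $\sum_{S'}\partial_{h_{S'}}Q^{S'}(x)$. The terms with $\deg Q^{S'}<|S'|$ vanish identically, and we discard them. Among the remaining sets, choose $S$ for which $D=\deg Q^S$ is largest. Then $|S|\le D$. Also $D\ge1$, because $Q^S$ is non-zero and vanishes at the origin.

Apply the Cauchy--Schwarz inequality $D$ times, differentiating once in each variable $h_i$ with $i\in S$ and $D-|S|$ times in $x$. Call the increments $y_1,\dots,y_D$. A term with $S'\not\supset S$ is annihilated, as it is independent of one of the variables concerned. A term with $S'\supset S$ becomes
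$$\partial_{y_1}\cdots\partial_{y_D}\partial_{h_{S'\setminus S}}Q^{S'}\Bigl(x+\sum_{i\in S}h_i\Bigr),$$
which is zero unless $S'=S$, since $\deg Q^{S'}\le D$. Hence the $2^D$-th power of the left-hand side is at most $\E\,e(\partial_{y_1}\cdots\partial_{y_D}Q^S)=\|e(Q^S)\|_{U^D}^{2^D}$.
\end{proof}

\begin{proposition}[Large averages come from relations]\label{inv-cube}
Let $g_u\colon G\to\D$ for $u\in L$, and suppose that
$$\Bigl|\E_{z\in C^m(G)}\prod_{u\in L}g_u(z(u))\Bigr|\ge\delta>0.$$
Then there is a relation $(Q_u)_{u\in L}$ with $|\E_xg_u(x)e(-Q_u(x))|\ge c(p,m,\delta)>0$ for every $u\in L$.
\end{proposition}

\begin{proof}
Put $\eta(N)\coloneqq\delta/(8N^{|L|+1})$. Corollary \ref{decomp} provides an $\eta$-regular group $\cP$ of polynomials, of order $N=O_{p,m,\delta}(1)$, such that
$$\|g_u-\E(g_u|\cP)\|_{U^{m+1}}\le\frac{\delta}{2|L|}\qquad(u\in L).$$
Place the constant function $1$ at the vertices outside $L$. By the Gowers--Cauchy--Schwarz inequality and the monotonicity of the Gowers norms, we may replace the $g_u$ by $\E(g_u|\cP)$ one at a time, at a total cost of at most $\delta/2$.

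The function $\E(g_u|\cP)$ is a $\D$-valued function of the homomorphism $Q\mapsto Q(x)$ from $\cP$ to $\T$. Fourier expansion on the dual group of $\cP$ gives
$$\E(g_u|\cP)=\sum_{Q\in\cP}\lambda_u(Q)e(Q),\qquad|\lambda_u(Q)|\le1.$$
Insert these expansions into the average. By Lemma \ref{bias} and regularity, the tuples in $\cP^L$ that are not relations contribute at most $N^{|L|}\eta(N)\le\delta/8$. So some relation has $\prod_u|\lambda_u(Q_u)|\ge\delta/(4N^{|L|})$, and each factor obeys the same lower bound. Finally, regularity gives $|\E_xe(Q(x))|\le\eta(N)$ for non-zero $Q\in\cP$. Therefore
$$|\E_xg_u(x)e(-Q_u(x))|\ge|\lambda_u(Q_u)|-N\eta(N)\ge\frac{\delta}{8N^{|L|}}.\qedhere$$
\end{proof}

\section{A test for cubics}\label{cubic-sec}

We now prove Theorem \ref{cubic}. Here $p=2$, $d=3$, $k=0$, so that $(a_0,a_1,a_2)=(3,1,0)$. Put $f=(-1)^F$, and let $\cT(f)=2\alpha(F)-1$ be the average of the product of the $56$ sampled values of $f$. Note that $\|f\|_{3,0}=2\agr_3(F)-1$. Throughout, $l$ ranges over $\F_2^3\setminus\{0\}$.

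\subsection{The direct estimate}

We first check that a classical cubic $P\colon G\to\F_2$ always satisfies \eqref{fano}. The form $T(h,h',h'')=\partial_h\partial_{h'}\partial_{h''}P$ is trilinear. It is alternating, because $\partial_h^2P=-2\partial_hP=0$. The cross product of a basis of $l^\perp$ is $l$. So the terms of \eqref{fano} with a given $l$ add up to
$$l_1T(b_2,b_3,c_0+l\cdot c)+l_2T(b_1,b_3,c_0+l\cdot c)+l_3T(b_1,b_2,c_0+l\cdot c).$$
This is a polynomial in $l$ of degree at most two without constant term, so its sum over $l$ is zero. Thus $\cT(f)$ is unchanged when a cubic is added to $F$.

Suppose that $\|f\|_{3,0}\ge\eps$. By the invariance just proved we may assume that $\E f\ge\eps$. Put $f_l(x)\coloneqq\prod_{v\in l^\perp}f(x+v\cdot b)$. Averaging in the $x_l$ gives
$$\cT(f)=\E_{b_1,b_2,b_3}\E_{c_0,\dots,c_3}\prod_l\sum_{\xi\in G}\widehat{f_l}(\xi)^2(-1)^{\xi\cdot(c_0+l\cdot c)}.$$
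After expanding the product and averaging in $c_0,\dots,c_3$, every term is non-negative. Keeping only the zero frequencies, we obtain
\begin{equation}\label{planes}
\cT(f)\ge\E_{b_1,b_2,b_3}\prod_l(\E_xf_l(x))^2.
\end{equation}

Call a two-dimensional subspace $\Pi\le G$ \emph{good} if $\E_x\prod_{h\in\Pi}f(x+h)\ge\eps^4/2$. Choose $s\ge3$ with $3\cdot2^{-s}\le\eps^4/2$. For a subspace $U$ of dimension $s$, two applications of Cauchy--Schwarz give
$$\E_{h,h'\in U}\E_x\Delta_h\Delta_{h'}f(x)\ge\eps^4.$$
The pair $h,h'$ is linearly dependent with probability at most $3\cdot2^{-s}$, so $U$ contains a good plane.

By the Graham--Leeb--Rothschild theorem \cite{glr}, there is $N=N(s)$ such that every $2$-colouring of the planes of $\F_2^N$ is constant on the planes of some $s$-dimensional subspace. Hence every $N$-dimensional subspace of $G$ contains a three-dimensional subspace all of whose planes are good. If $n\ge N$, it follows by averaging that $b_1,b_2,b_3$ form a basis of such a subspace with probability at least $2^{-3N-2}$. If $n<N$, then with probability at least $2^{-3N}$ all the $b_i$ vanish, and then every $f_l$ equals $1$. In either case \eqref{planes} gives
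$$\cT(f)\ge2^{-3N-2}(\eps^4/2)^{14}.$$

\subsection{The inverse estimate}

Write $x_l=x+h_l$. The $56$ points then become the values of a random $14$-cube on the set $L$ of vertices
$$u=(\tau,v,w)\in\{0,1\}^7\times\{0,1\}^3\times\{0,1\}^4$$
for which, for some $l$, the vector $\tau$ is the $l$-th unit vector, $v\in l^\perp$, and $w=(w_0,w_1,w_2,w_3)=\omega(1,l)$ with $\omega\in\{0,1\}$. Let $L_l$ denote the eight vertices with a given $l$. Two suitable coordinates of $v$, together with $w_0$, identify $L_l$ with $\{0,1\}^3$.

By Proposition \ref{inv-cube} and Lemma \ref{digits}, it is enough to show that every relation $(Q_u)_{u\in L}$ satisfies $\deg Q_u\le3$ and $\deg 2Q_u\le1$. (The latter forces $4Q_u=0$.)

The indicator of a point of $L_l$ agrees on $L$ with $\tau_l$ times an integer cubic. By \eqref{rel}, $\deg Q_u\le3$ for all $u$. Let $\bar Q_u$ be the class of $2Q_u$ modulo polynomials of degree at most one. Doubling lowers degrees by \eqref{mult-p}, so $2\bar Q_u=0$. For the same reason, \eqref{rel} implies that
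$$\sum_{u\in L}R(u)\bar Q_u=0\qquad\text{whenever }\deg R\le3.$$
Taking $R$ to be the indicator of an edge of $L_l$, we see that $\bar Q_u$ has a constant value $\bar Q_l$ on $L_l$.

If $\{i,i',i''\}=\{1,2,3\}$, then $\sum_{v\in l^\perp}v_{i'}v_{i''}\equiv l_i\pmod2$. The choices $R=v_{i'}v_{i''}w_j$ with $0\le j\le3$ therefore give
$$\sum_ll_i\bar Q_l=0,\qquad\sum_ll_il_j\bar Q_l=0\qquad(1\le i,j\le3).$$
The second family of equations shows that $\bar Q_l=\bar Q_{111}$ when $l$ has weight two. The first then shows the same for weight one. So all the $\bar Q_u$ have a common value $\bar Q$.

Finally take the quadratic
$$R\coloneqq v_1w_1+v_2w_2+v_3w_3.$$
As $v\in l^\perp$, its values on $L$ are $0$ and $2$. It equals $2$ exactly when $\omega=1$ and the supports of $v$ and $l$ share precisely two elements. This happens at $3\cdot3=9$ points, so $\sum_L\binom R2$ is odd. By \eqref{rel}, the sum of $2Q_u$ over these nine points has degree at most one. Hence $\bar Q=9\bar Q=0$, and Theorem \ref{cubic} follows.

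\section{Isolating a vertex}\label{iso-sec}

We return to general $p,d,k$. The following definition is the general form of the obstruction just used.

\begin{definition}[Isolating configurations]
Let $(u_i)_{i\in I}$ be a finite family of points of $\{0,1\}^m$, with a distinguished index $*\in I$. It is \emph{isolating} if for every $0\le j\le J$ there is an integer polynomial $R_j$ of degree at most $a_j+1$ such that
$$R_j(u_*)=p^j,\qquad R_j(u_i)=0\quad(i\ne*).$$
\end{definition}

In particular $u_*$ differs from all the other $u_i$, although those may coincide with each other. A single point is isolating.

We also need to describe how elements of $\Poly^{d,k}(G)$ restrict to cubes. For $s\ge0$, let $\kappa(s)$ be the number of $j\in\{0,\dots,k\}$ with $a_j\ge s$. This is non-increasing in $s$, and it vanishes for $s>d$. Let $\cF_m$ be the finite group of functions $\phi\colon\{0,1\}^m\to\T$ of the form
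$$\phi(u)=\sum_{S\subset[m]}\phi_Su^S,\qquad p^{\kappa(|S|)}\phi_S=0.$$
Since $\kappa$ is non-increasing, fixing some coordinates of such a function gives another function of this form. Moreover,
\begin{equation}\label{restrict}
P\circ z\in\cF_m\qquad\text{for all }P\in\Poly^{d,k}(G),\ z\in C^m(G).
\end{equation}
To see this, use \eqref{newton} and put $j=\kappa(|S|)$. If $j=k+1$, then $p^jP=0$. Otherwise $\deg p^jP\le a_j<|S|$ by \eqref{mult-p}. In both cases $p^j\partial_{h_S}P=0$.

\begin{proposition}[Cancelling an isolating configuration]\label{step}
Let $(u_i)_{i\in I}$ be isolating in $\{0,1\}^m$. Then there are $m',K\ge1$ and cube maps $M_0,\dots,M_K\colon\{0,1\}^m\to\{0,1\}^{m'}$ such that:
\begin{itemize}
\item[(a)] $\phi(M_0u_i)=\sum_{l=1}^K\phi(M_lu_i)$ for every $\phi\in\cF_{m'}$ and every $i\in I$;
\item[(b)] the family $(M_lu_i)_{0\le l\le K,\,i\in I}$ is isolating, with distinguished index $(0,*)$.
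\end{itemize}
\end{proposition}

Property (a) is required at each point separately. Property (b) says that the polynomials $R_j$ can nevertheless tell the copy $M_0$ from all the others. The rest of this section proves the proposition. Fix polynomials $R_0,\dots,R_J$ as in the definition.

\subsection{Two invariants of a word}

Let $b\coloneqq2\sum_{j=0}^J(a_j+1)$. We view $B\coloneqq\{0,1\}^b$ as an alphabet, and write a letter as $y=(y_j^+,y_j^-)_{0\le j\le J}$ with $y_j^\pm\in\{0,1\}^{a_j+1}$. Let $\pi(v)$ denote the product of the coordinates of $v$. The first invariant is $\rho=(\rho_0,\dots,\rho_J)\colon B\to\Z^{J+1}$, where
$$\rho_j(y)\coloneqq\pi(y_j^+)-\pi(y_j^-).$$

For the second, take the free associative ring on symbols $X_S$ for $\emptyset\ne S\subset[b]$, graded by $\deg X_S=|S|$. Let $\cA$ be its quotient obtained by reducing the part of degree $s$ modulo $p^{\kappa(s)}$, for every $s\ge0$. As $\kappa$ is non-increasing and eventually zero, $\cA$ is a finite graded ring. Write $\cA_{\ge s}$ for the sum of its parts of degree at least $s$. Then $H\coloneqq1+\cA_{\ge1}$ is a finite group, and we define $\gamma\colon B\to H$ by
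$$\gamma(y)\coloneqq1+\sum_{\emptyset\ne S\subset[b]}y^SX_S.$$
We extend both invariants to words $\mathbf y=(y^1,\dots,y^r)\in B^r$ by
$$\rho(\mathbf y)\coloneqq\rho(y^1)+\dots+\rho(y^r),\qquad\gamma(\mathbf y)\coloneqq\gamma(y^1)\cdots\gamma(y^r).$$
The coefficient of $X_{S_1}\cdots X_{S_t}$ in $\gamma(\mathbf y)$ is
\begin{equation}\label{quasi}
\sum_{n_1<\dots<n_t}(y^{n_1})^{S_1}\cdots(y^{n_t})^{S_t}.
\end{equation}

\begin{lemma}\label{order}
If $0\le j\le J$ and $\xi\in\cA_{\ge a_j+1}$, then $(1+\xi)^{p^j}=1$.
\end{lemma}

\begin{proof}
Let $1\le t\le p^j$, and let $p^{j-i}$ be the largest power of $p$ dividing $t$. Then $p^i$ divides $\binom{p^j}t$. By \eqref{growth} we have $t(a_j+1)\ge p^{j-i}(a_j+1)\ge a_i+1$, so $\xi^t\in\cA_{\ge a_i+1}$. Since $\kappa(a_i+1)\le i$, this ideal is annihilated by $p^i$. Thus $\binom{p^j}t\xi^t=0$.
\end{proof}

We now find words on which $\rho$ reproduces the $R_j$ while $\gamma$ is trivial. The iterated differences below are the usual ones for polynomial maps into nilpotent groups \cite{leibman}.

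\begin{lemma}[Invisible words]\label{word}
There are $r\ge1$ and a cube map $W\colon\{0,1\}^m\to B^r$ such that
$$\gamma(Wu_i)=1,\qquad\rho_j(Wu_i)=R_j(u_i)\qquad(i\in I,\ 0\le j\le J).$$
\end{lemma}

\begin{proof}
Let $\cW$ be the set of functions $\{0,1\}^m\to H\times\Z^{J+1}$ of the form $(\gamma\circ W,\rho\circ W)$, where $W$ is a cube map into $B^r$ for some $r\ge1$. Concatenation shows that $\cW$ is closed under pointwise products. It is also closed under inverses. Indeed, let $\overline W$ be obtained from $W$ by exchanging $y_j^+$ and $y_j^-$ for all $j$ in every letter, and concatenate $|H|-1$ copies of $W$ with $|H|$ copies of $\overline W$. The resulting invariants are $(\gamma\circ W)^{-1}$ and $-\rho\circ W$. So $\cW$ is a group.

Fix $j$ and put $s=a_j+1$. Let $\iota\colon\{0,1\}^s\to B$ place its argument in the slot $y_j^+$, with zeros elsewhere. Then $\rho(\iota v)=\pi(v)\mathbf e_j$, where $\mathbf e_j$ is the $j$-th basis vector. For a group-valued function $\Gamma$ on $\{0,1\}^s$, define
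$$D_i\Gamma(v)\coloneqq\Gamma(v)\,\Gamma(v|_{v_i=0})^{-1}.$$
Let $\Gamma_*\coloneqq D_1\cdots D_s(\gamma\circ\iota,\rho\circ\iota)$. Its second component is $\pi(v)\mathbf e_j$, since $D_i\pi=\pi$.

To compute the first component, consider the functions
$$v\mapsto\sum_{T\subset[s]}\xi_Tv^T,\qquad\xi_T\in\cA_{\ge|T|}.$$
They form a ring that contains $\gamma\circ\iota$ and is stable under setting a variable to zero. The inverse of an $H$-valued function is a positive power of it. So the first component of $\Gamma_*$ belongs to this ring. It equals $1$ whenever some $v_i$ is zero, because $D_i$ creates this property and the other operators preserve it. It is therefore of the form $1+\pi(v)\xi$ with $\xi\in\cA_{\ge s}$. With $h\coloneqq1+\xi$, we have shown that
$$\Gamma_*(v)=\bigl(h^{\pi(v)},\pi(v)\mathbf e_j\bigr),$$
and Lemma \ref{order} gives $h^{p^j}=1$.

On $\{0,1\}^m$ write $R_j(u)=\sum_{|S|\le s}c_Su^S$ with $c_S\in\Z$. Let $M_S\colon\{0,1\}^m\to\{0,1\}^s$ list the coordinates in $S$ and pad them with ones, so that $\pi(M_Su)=u^S$. By construction $\Gamma_*\circ M_S$ is a product of elements of $\cW$ and their inverses. Hence $\cW$ contains
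$$\prod_S(\Gamma_*\circ M_S)^{c_S}=\bigl(h^{R_j},R_j\mathbf e_j\bigr).$$
Each $R_j(u_i)$ is a multiple of $p^j$, so the first component equals $1$ at every $u_i$. Multiplying these elements of $\cW$ over $j=0,\dots,J$ proves the lemma.
\end{proof}

\subsection{A Ramsey argument}

The invariant $\gamma$ only controls the polynomials \eqref{quasi}. We reduce to these by the symmetrization argument of Alon and Beigel \cite{ab}, which was used in \cite{gt,bsst} to bound correlations. Here duality turns it into a linear identity.

Let $W$ and $r$ be as in Lemma \ref{word}. For an increasing map $\theta\colon[r]\to[N]$, let $W_\theta\colon\{0,1\}^m\to B^N$ be the cube map that puts the letters of $W$ in positions $\theta(1),\dots,\theta(r)$ and the zero letter elsewhere.

\begin{lemma}\label{ramsey}
If $N$ is large enough, there are integers $\mu_\theta\ge0$ such that
$$\phi(0)=\sum_\theta\mu_\theta\,\phi(W_\theta u_i)\qquad\text{for all }\phi\in\cF_{bN},\ i\in I.$$
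\end{lemma}

\begin{proof}
On the finite abelian group of tuples $\vec\phi=(\phi_i)_{i\in I}$ with $\phi_i\in\cF_{bN}$, consider the characters
$$\chi(\vec\phi)\coloneqq\sum_i\phi_i(0),\qquad\chi_\theta(\vec\phi)\coloneqq\sum_i\phi_i(W_\theta u_i).$$
The lemma asserts that $\chi$ lies in the subgroup generated by the $\chi_\theta$. By duality, this holds if $\chi$ vanishes on their common kernel. It therefore suffices to find, for each $\vec\phi$, some $\theta$ with $\chi_\theta(\vec\phi)=\chi(\vec\phi)$.

For $1\le t\le d$, colour each subset $\{n_1<\dots<n_t\}$ of $[N]$ by the list of the coefficients of the monomials $(y^{n_1})^{S_1}\cdots(y^{n_t})^{S_t}$ in the $\phi_i$. Here $S_1,\dots,S_t$ range over the non-empty subsets of $[b]$, and $i$ ranges over $I$. The number of colours is bounded independently of $N$. So for large $N$, Ramsey's theorem gives an $r$-element set whose $t$-element subsets have a common colour for each $t\le d$. Let $\theta$ enumerate this set.

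Define an additive map $\Lambda_i\colon\cA\to\T$ as follows. Send $1$ to $\phi_i(0)$. Send $X_{S_1}\cdots X_{S_t}$ to the common value of the corresponding coefficients of $\phi_i$, or to zero if $t>\min(r,d)$. This is well defined, because the coefficients of degree $s$ are annihilated by $p^{\kappa(s)}$. By \eqref{quasi}, the value of $\phi_i$ at a word $\mathbf y\in B^r$ placed along $\theta$ is $\Lambda_i(\gamma(\mathbf y))$. Thus
$$\phi_i(W_\theta u_i)=\Lambda_i(\gamma(Wu_i))=\Lambda_i(1)=\phi_i(0)$$
for every $i$, as required.
\end{proof}

\begin{proof}[Proof of Proposition \ref{step}]
Take $m'=m+bN$ and $M_0u\coloneqq(u,0)$. Let $M_1,\dots,M_K$ list the maps $u\mapsto(u,W_\theta u)$, each repeated $\mu_\theta$ times. The list is non-empty, as one sees by taking $\phi$ constant in Lemma \ref{ramsey}. Property (a) is that lemma applied to the function $\phi(u_i,\cdot)\in\cF_{bN}$.

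For (b), consider the integer polynomials
$$R'_j(u,\mathbf y)\coloneqq R_j(u)-\rho_j(\mathbf y),$$
which have degree at most $a_j+1$. Since $\rho$ vanishes on the zero letter, we have $R'_j(M_0u_i)=R_j(u_i)$. By Lemma \ref{word}, we have $R'_j(M_lu_i)=0$ for $l\ge1$. This is the required property.
\end{proof}

\section{A test for every degree and depth}\label{test-sec}

\subsection{Constructing the pattern}

Start from the one-point configuration, with $m_0=0$ and $I_0=\{*\}$, and apply Proposition \ref{step} $d$ times. For $0\le r<d$ this gives cube maps
$$M_{r,0},\dots,M_{r,K_r}\colon\{0,1\}^{m_r}\to\{0,1\}^{m_{r+1}}.$$
It also gives isolating configurations $(u_i)_{i\in I_r}$ in $\{0,1\}^{m_r}$ for $0\le r\le d$, where
$$I_{r+1}=\{0,\dots,K_r\}\times I_r,\qquad u_{(l,i)}=M_{r,l}u_i.$$
None of these objects depends on $n$.

Let $t=(t_{r,l})$ be a family of cubes $t_{r,l}\in C^{m_r}(G)$, indexed by $0\le r<d$ and $0\le l\le K_r$. Given $f\colon G\to\D$, define $\Phi_r=\Phi_r^{f,t}\colon C^{m_r}(G)\to\D$ by $\Phi_0\coloneqq f$ and
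\begin{equation}\label{recursion}
\Phi_{r+1}(z)\coloneqq\Phi_r(z\circ M_{r,0}+t_{r,0})\prod_{l=1}^{K_r}\overline{\Phi_r(z\circ M_{r,l}+t_{r,l})}.
\end{equation}
Note that $\Phi_r$ involves only the $t_{r',l}$ with $r'<r$. By induction,
\begin{equation}\label{expand}
\Phi_r(z)=\prod_{i\in I_r}f^{[\sigma_i]}(z(u_i)+y_i)
\end{equation}
for certain signs $\sigma_i$ and shifts $y_i$. The distinguished index has sign $+1$. The shifts are given by $y_*=0$ at level zero and $y_{(l,i)}=y_i+t_{r,l}(u_i)$, so they depend linearly on $t$. We set
\begin{equation}\label{def-T}
\cT(f)\coloneqq\E_t\bigl|\E_{z\in C^{m_d}(G)}\Phi_d^{f,t}(z)\bigr|^2.
\end{equation}
Expand the square using two independent cubes, with base points $x$ and $x+h$. By \eqref{expand}, $\cT$ is then the average associated to a pattern with
$$q=2|I_d|=2\prod_{r<d}(K_r+1)$$
points. It is clearly real and non-negative.

\subsection{Invariance and the direct estimate}

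\begin{lemma}[Degree lowering]\label{lower}
Let $P\in\Poly^{d,k}(G)$, and fix $t$. For each $0\le r\le d$ there are $w_i\in\Poly^{d,k}(G)$, $i\in I_r$, of degree at most $d-r$, such that
$$\Phi_r^{e(P),t}(z)=e\Bigl(\sum_{i\in I_r}w_i(z(u_i))\Bigr)\qquad\text{for all }z\in C^{m_r}(G).$$
\end{lemma}

\begin{proof}
For $r=0$ take $w_*=P$. Suppose that the claim holds for some $r<d$. Put $\epsilon_0=1$ and $\epsilon_l=-1$ for $l\ge1$. By \eqref{recursion}, the phase of $\Phi_{r+1}(z)$ is
$$\sum_{i\in I_r}\sum_{l=0}^{K_r}\epsilon_l\,w_i\bigl(z(M_{r,l}u_i)+t_{r,l}(u_i)\bigr).$$
By \eqref{restrict} and Proposition \ref{step}(a), we have $\sum_l\epsilon_lw_i(z(M_{r,l}u_i))=0$ for each $i$. Subtracting these identities, we see that we may take
$$w_{(l,i)}\coloneqq\epsilon_l\,\partial_{t_{r,l}(u_i)}w_i.$$
This lies in $\Poly^{d,k}(G)$ and has degree at most $d-r-1$.
\end{proof}

For $r=d$, the lemma says that $\Phi_d^{e(P),t}$ is a constant of modulus one. Since $\Phi_d^{f,t}$ is multiplicative in $f$, this proves part (i) of Theorem \ref{main}.

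By part (i), part (ii) reduces to the inequality $\cT(f)\ge|\E f|^q$. Let $\nu_r\coloneqq\E_z\Phi_r(z)$, regarded as a function of $t$. Fix $z$ and the shifts at levels below $r$. As the $t_{r,l}$ vary, the cubes $z\circ M_{r,l}+t_{r,l}$ are independent and uniform in $C^{m_r}(G)$. Hence
$$\E_{t_{r,0},\dots,t_{r,K_r}}\nu_{r+1}=\nu_r\,\overline{\nu_r}^{\,K_r}.$$
The triangle inequality and Jensen's inequality now give
$$\E_t|\nu_{r+1}|\ge\bigl(\E_t|\nu_r|\bigr)^{K_r+1}.$$
As $\nu_0=\E f$, we conclude that $\cT(f)\ge(\E_t|\nu_d|)^2\ge|\E f|^q$.

\subsection{Concluding the argument}

Suppose that $\cT(f)\ge\delta$. By \eqref{def-T} we may fix $t$ with $|\E_z\Phi_d(z)|\ge\delta^{1/2}$. Let $L\coloneqq\{u_i:i\in I_d\}$, and collect the factors of \eqref{expand} that lie over the same vertex:
$$g_u(x)\coloneqq\prod_{i\in I_d:\,u_i=u}f^{[\sigma_i]}(x+y_i)\qquad(u\in L).$$
Then $\Phi_d(z)=\prod_{u\in L}g_u(z(u))$. Write $*$ for the distinguished index of $I_d$. It is the only index over $u_*$, so $g_{u_*}$ is a translate of $f$.

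Proposition \ref{inv-cube} gives a relation $(Q_u)_{u\in L}$ such that $Q\coloneqq Q_{u_*}$ satisfies
$$|\E_xf(x+y_*)e(-Q(x))|\ge c$$
for some $c>0$ depending only on $p,d,k,\delta$. Apply \eqref{rel} to the polynomials $R_j$ attached to the isolating configuration $(u_i)_{i\in I_d}$. Since $\sum_uR_j(u)Q_u=p^jQ$, we obtain
$$\deg(p^jQ)\le a_j\qquad(0\le j\le J).$$
Lemma \ref{digits} and the translation invariance of $\|\cdot\|_{d,k}$ now give part (iii). This completes the proof of Theorem \ref{main}.

\begin{proof}[Proof of Corollary \ref{rm}]
Fourier expansion on $\F_p$ gives
$$\alpha(F)=\frac1p+\frac1p\sum_{a\in\F_p\setminus\{0\}}\cT(e(aF/p)),$$
and every term of the sum is non-negative. If $F$ has degree at most $d$, then every term equals $1$ by Theorem \ref{main}(i).

Suppose that $F$ agrees with a polynomial $P$ of degree at most $d$ on a proportion at least $\frac1p+\eps$ of the points. The same expansion gives $a\ne0$ with $|\E\,e(a(F-P)/p)|\ge\eps$. By Theorem \ref{main}(ii), $\alpha(F)\ge\frac1p+\frac{\eps^q}p$.

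Conversely, if $\alpha(F)\ge\frac1p+\delta$, then $\cT(e(aF/p))\ge\delta$ for some $a\ne0$. By Theorem \ref{main}(iii) there is $P$ of degree at most $d$ with $|\E\,e(a(F-P)/p)|\ge c$. The distribution of $F-P$ is then at $\ell^1$ distance at least $c$ from uniform, so it gives mass at least $\frac1p+\frac c{2p}$ to some value. Adding that value to $P$ gives the claim.
\end{proof}

\appendix

\section{Non-classical polynomials, digits, and regularity}\label{app}

\subsection{Polynomials and their digits}

For $x\in G$, let $|x|\in\{0,\dots,p-1\}^n$ be its standard representative. We use the following classification.

\begin{lemma}[{\cite[Lemma 1.7]{tz-low}}]\label{classif}
Every polynomial $Q\colon G\to\T$ can be written uniquely as a finite sum
$$Q(x)=Q(0)+\sum_{j\ge0}\frac{R_j(|x|)}{p^{j+1}}\bmod1,$$
where each $R_j$ has coefficients in $\{0,\dots,p-1\}$, no constant term, and degree less than $p$ in each variable. For $s\ge0$, such a sum has degree at most $s$ if and only if $\deg R_j\le s-j(p-1)$ for all $j$.
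\end{lemma}

Multiplication by $p$ shifts the sequence $(R_j)$. Hence $\deg R_j\le\deg(p^jQ)$, and
\begin{equation}\label{mult-p}
\deg(pQ)\le\max(\deg Q-(p-1),0).
\end{equation}
We also note that if $R\in\mathbb Q[x_1,\dots,x_n]$ is integer-valued, then
\begin{equation}\label{intval}
\deg\frac{R(|x|)}{p^{j+1}}\le\deg R+j(p-1).
\end{equation}
Indeed, $R$ is an integer combination of products $\prod_i\binom{x_i}{\alpha_i}$ with $\sum_i\alpha_i\le\deg R$. The products with some $\alpha_i\ge p$ vanish at $|x|$. The others have denominators prime to $p$ and degree less than $p$ in each variable. Reducing their coefficients modulo $p^{j+1}$ and expanding them in base $p$, we obtain \eqref{intval} from Lemma \ref{classif}.

The next lemma explains the sequence \eqref{profile}. Its proof uses the standard operation $R\mapsto(R-R^p)/p$, which for $p=2$ is $R\mapsto-\binom R2$.

\begin{lemma}[Passing to digits]\label{digits}
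Let $Q$ be a polynomial with $Q(0)=0$ and $\deg(p^jQ)\le a_j$ for $0\le j\le J$. Then every $f\colon G\to\C$ satisfies
$$\|f\|_{d,k}\ge c(p,d,k)\,|\E_xf(x)e(-Q(x))|$$
for some $c(p,d,k)>0$.
\end{lemma}

\begin{proof}
We first claim the following for $j\ge k$: if $R$ is integer-valued and $p^{j-k}\deg R\le a_k$, then $R(|x|)\bmod p^{j+1}$ is a function of at most $2^{j-k}$ elements of $\Poly^{d,k}(G)$.

For $j=k$, the function $R(|x|)/p^{k+1}$ itself lies in $\Poly^{d,k}(G)$, by \eqref{intval}. For $j>k$, write $R=R^p+pR'$. By Fermat's little theorem $R'$ is integer-valued, and its degree is at most $p\deg R$. The residue $R^p\bmod p^{j+1}$ is determined by $R\bmod p^j$, and $pR'\bmod p^{j+1}$ is determined by $R'\bmod p^j$. The claim follows by induction.

Since $a_J=0$ and $Q(0)=0$, we have $p^JQ=0$. By Lemma \ref{classif},
$$Q(x)=\sum_{j<J}\frac{R_j(|x|)}{p^{j+1}},\qquad\deg R_j\le a_j.$$
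The terms with $j\le k$ lie in $\Poly^{d,k}(G)$ by \eqref{intval}. The claim applies to the remaining terms, as $p^{j-k}a_j\le a_k$. So $Q$ is a function of $C=O_{p,d,k}(1)$ elements of $\Poly^{d,k}(G)$.

Fourier expansion on $(p^{-k-1}\Z/\Z)^C$ now writes $e(Q)$ as a combination of $p^{(k+1)C}$ phases $e(P)$ with $P\in\Poly^{d,k}(G)$, with coefficients of modulus at most one. The lemma follows.
\end{proof}

\subsection{The inverse theorem and the regularity lemma}

\begin{theorem}[Inverse theorem \cite{tz-low}]\label{tz}
For $s\ge1$ and $\delta>0$ there is $c=c(p,s,\delta)>0$ with the following property. If $f\colon G\to\D$ has $\|f\|_{U^{s+1}}\ge\delta$, then $|\E_xf(x)e(-Q(x))|\ge c$ for some polynomial $Q\colon G\to\T$ of degree at most $s$.
\end{theorem}

Let $\cP$ be a finite group of polynomials on $G$ that vanish at the origin. A function is \emph{$\cP$-measurable} if it is determined by the values of the elements of $\cP$, and $\E(\cdot|\cP)$ denotes the corresponding conditional expectation. Given $\eta\colon\N\to(0,1]$, we say that $\cP$ is \emph{$\eta$-regular} if
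$$\|e(Q)\|_{U^{\deg Q}}\le\eta(|\cP|)\qquad\text{for every non-zero }Q\in\cP.$$

\begin{theorem}[Regularity lemma \cite{bfhhl,tz-low}]\label{reg}
For any $s,C\ge1$ and $\eta\colon\N\to(0,1]$ there is $C'=C'(p,s,C,\eta)$ with the following property. Any $C$ polynomials of degree at most $s$ on $G$ are measurable with respect to a single $\eta$-regular group of polynomials of degree at most $s$ and of order at most $C'$.
\end{theorem}

In the literature this is stated in terms of rank. The polynomial regularity lemma of \cite[\S2]{bfhhl} refines the given polynomials to a factor of bounded complexity, whose rank exceeds any prescribed function of that complexity. By \cite[Theorem 1.20]{tz-low}, a polynomial $Q$ of large rank has small $\|e(Q)\|_{U^{\deg Q}}$. The group generated by the polynomials of the factor is the required $\cP$. See also \cite{hhl}.

\begin{corollary}[Decomposition]\label{decomp}
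Let $s,M\ge1$, $\eps>0$ and $\eta\colon\N\to(0,1]$. For any $g_1,\dots,g_M\colon G\to\D$ there is an $\eta$-regular group $\cP$, of order bounded in terms of $p,s,M,\eps,\eta$, such that $\|g_i-\E(g_i|\cP)\|_{U^{s+1}}\le\eps$ for all $i$.
\end{corollary}

\begin{proof}
Start from $\cP=\{0\}$. If the conclusion fails for some $i$, Theorem \ref{tz} gives a polynomial $Q$ of degree at most $s$ whose phase has correlation at least $c=c(p,s,\eps)>0$ with $g_i-\E(g_i|\cP)$. Use Theorem \ref{reg} to pass to an $\eta$-regular group with respect to which $Q$ and all the elements of $\cP$ are measurable. This increases $\sum_i\|\E(g_i|\cP)\|_{L^2}^2$ by at least $c^2$. The sum never exceeds $M$, so the process stops after at most $M/c^2$ steps.
\end{proof}

\end{document}
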